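\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title[Rational curves through random points]{Random points and the enumerative geometry of real and complex rational plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N_d$ be the number of rational plane curves of degree $d$ through $3d-1$ generic points. Let $E_d$ be the average number of these curves that are real when the points are independent and uniform in $\RP^2$. We prove that there are constants $c,C>0$ such that, for all large $d$,
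\[ e^{-Cd}\le \frac{E_d}{N_d}\le e^{-cd}. \]
The same holds for every positive $C^2$ density on $\RP^2$. The lower bound follows from work of Welschinger and of Itenberg, Kharlamov and Shustin; the upper bound is new. In particular, almost all the rational curves through a typical real configuration are imaginary.

The proof reads $E_d$ and $N_d$ as masses of one Monge--Amp\`ere measure on the space of stable maps, and uses the solitary nodes of the curves to separate them.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Rational curves through random points}
Twelve rational cubics pass through eight generic points of $\CP^2$. In degree $d$ one has to fix
\[ n=3d-1 \]
points, and the number $N_d$ of rational curves through them is given by Kontsevich's recursion \cite{KM}: $1,1,12,620,87304,\dots$. The growth of this sequence was found by Di Francesco and Itzykson \cite{DI} (see \cite{Zinger} for proofs and for the refinements of Guo and Tian):
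\begin{equation}\label{eq:DI}
N_d=(3d-1)!\,\varkappa^{\,d+o(d)},\qquad \varkappa=0.138\ldots
\end{equation}

If the points are real, the number of real curves depends on their position. For cubics it is $8$, $10$ or $12$ \cite{DK}. Welschinger \cite{Wel} discovered that the count becomes an invariant $W_d$ if each real curve is given a sign according to the parity of its number of \emph{solitary nodes}, the real points where two conjugate branches cross. Itenberg, Kharlamov and Shustin \cite{IKS} then proved that
\begin{equation}\label{eq:IKS}
\log W_d=\log N_d+O(d).
\end{equation}
So the proportion of real curves is always at least $e^{-Cd}$.

Much less is known from above. Whether all the curves can be real is an open instance of Fulton's question on reality in enumerative geometry, see \cite{Sottile,BP}. For large $d$ this does not happen for configurations close to the tropical limit, by a result of Itenberg and Mikhalkin \cite{IM}. Those configurations are very degenerate, and one would like to know what happens for a typical one:
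\begin{center}\emph{What proportion of the rational curves through $3d-1$ random real points is real?}\end{center}
To our knowledge, it was not even known that this proportion does not tend to $1$.

The corresponding question for lines on hypersurfaces was studied by Basu, Lerario, Lundberg and Peterson \cite{BLLP}, whose paper is our starting point. They wrote the average real count and the complex count as Kac--Rice integrals and compared the two up to an exponential factor. This gave them a square root law on the logarithmic scale. For plane curves \eqref{eq:IKS} rules out such a law. It also shows that a comparison which loses an exponential factor is of no use here, since the whole gap between $W_d$ and $N_d$ is at most exponential.

\subsection{The proportion of real curves}
Fix a probability measure $\mu$ on $\RP^2$ with a positive density of class $C^2$, for instance the uniform one. Let $E_d$ be the average number of real rational curves of degree $d$ through $n$ independent points with law $\mu$. In Theorem \ref{thm:main} we prove that, for some $c,C>0$ and all large $d$,
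\[ e^{-Cd}N_d\le W_d\le E_d\le e^{-cd}N_d. \]
Thus the error term in \eqref{eq:IKS} reflects a real loss of solutions, and not only cancellation between signs. Outside a set of configurations of exponentially small measure, the proportion of real curves is $e^{-\Theta(d)}$ (Corollary \ref{cor:main}).

The idea is the following. The curves through a point form a divisor in the space of complex curves. Averaging this divisor with respect to $\mu$ gives a closed positive current $S$. The measure $S^n$ has total mass $N_d$, and it gives mass $E_d$ to the real curves. At a solitary node two imaginary branches cross $\RP^2$ transversally. They add to $S$ a smooth positive term, which plays no part in the real count. We trade this term for a corner of the potential along the real locus. A corner of slope $r$ multiplies the real mass by $1+cr$ for each solitary node in good position, while the total mass grows only by a factor $e^{Cr^2d}$ (Theorem \ref{thm:compare}). For small $r$ the gain wins, provided that a random curve has on the order of $d$ such nodes. We produce them by a local surgery (Proposition \ref{prop:insert}).

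\begin{remark}
Several ingredients have classical models. That the corners of a plurisubharmonic function along $\R^n$ control its Monge--Amp\`ere mass there goes back to Bedford and Taylor \cite{BT86}. Separating two growth rates by means of a frequently occurring local picture is the scheme of Kesten's pattern theorem \cite{Kesten}. Our use of Cauchy distributed perturbations comes from Krein's logarithmic integral condition, see \cite{Koosis}.
\end{remark}

Our argument concerns typical configurations. It does not decide whether some exceptional configuration has only real curves, nor whether $E_d/W_d$ grows exponentially.

\section{The real case}
\subsection{A general construction}
Choose orthonormal homogeneous coordinates $[X:Y:Z]$, put $(x,y)=(X/Z,Y/Z)$, and write $\mu=f\,dx\,dy$. Throughout, $d$ is large. The letters $c,C$ denote positive constants which may change from line to line. They may depend on $\mu$ and on constants fixed earlier, but not on $d$ or on the coordinates.

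The function $f(p)$ is comparable to $(1+|p|^2)^{-3/2}$, and $\log f$ has bounded Hessian. Hence
\begin{equation}\label{eq:f}
\log f(p+a)+\log f(p-a)-2\log f(p)\ge -C\log(1+|a|^2)\qquad(p,a\in\R^2).
\end{equation}

Let $V_d$ be the variety of irreducible nodal rational curves of degree $d$ which are transverse to the lines $X=0$ and $Z=0$ and miss their common point $o$. It is smooth of dimension $n$, and it contains all $N_d$ curves through generic points. We represent a curve by a parametrization $u(t)=(X(t)/Z(t),Y(t)/Z(t))$, where $U=(X,Y,Z)$ is a triple of polynomials of degree at most $d$. For a variation $\dot u$ put
\[ \alpha_t(\dot u)=\det(u'(t),\dot u(t)). \]
This vanishes on reparametrizations, so $\alpha_t$ is a covector on $V_d$. It is nonzero, as one sees by translating the curve, and $\alpha_t\,dt$ does not depend on the parameter. The function $Z^3\alpha_t(\dot u)=\pm\det(U,U',\dot U)$ is a polynomial in $t$ of degree at most $3d-2=n-1$. Therefore
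\begin{equation}\label{eq:vander}
\alpha_{t_1}\wedge\dots\wedge\alpha_{t_n}=\Omega_u\prod_{i<k}(t_k-t_i)\prod_i Z(t_i)^{-3},
\end{equation}
with $\Omega_u$ independent of the $t_i$.

A \emph{marked curve} is a real parametrization $u$ of a curve in $V_d$ together with distinct $t_1,\dots,t_n\in\RP^1$, up to real M\"obius transformations. Marked curves form a manifold $\mathcal M_d$ of dimension $2n$. Let $\nu_d$ be the pull-back of the density $\mu^{\otimes n}$ by the map $(u,t)\mapsto(u(t_1),\dots,u(t_n))$. It is invariant under permutations of the marked points. The Kac--Rice formula takes the following form.

\begin{prop}\label{prop:KR}
We have $E_d=\nu_d(\mathcal M_d)$ and
\[ \nu_d=|\alpha_{t_1}\wedge\dots\wedge\alpha_{t_n}|\prod_{i=1}^n f(u(t_i))\,|dt_i|. \]
\end{prop}
\begin{proof}
The first assertion is the area formula. For the second, the pull-back of $dx\wedge dy$ by $u(t_i)$ is $dt_i\wedge\alpha_{t_i}$ plus a form containing none of the $dt_k$. The latter forms do not contribute in top degree.
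\end{proof}

We write $\bar E_d=E_d/n!$ and $\bar N_d=N_d/n!$.

\subsection{The length of a random curve}
Let $\Lambda$ be the length of $u(\RP^1)$ in the round metric of $\RP^2$.

\begin{lemma}\label{lem:length}
For every $\ell>0$ we have $\nu_d\{\Lambda\le\ell d\}\le (C\ell)^{n-1}n!$.
\end{lemma}
\begin{proof}
Cut $u(\RP^1)$ at a point, parametrize it by arc length $\theta\in[0,\Lambda]$, and choose a unit normal along it. Let $s(\theta)$ be the covector giving the normal velocity of a variation. By Proposition \ref{prop:KR}, $\nu_d\le C^n|s(\theta_1)\wedge\dots\wedge s(\theta_n)|\,d\theta$. For $\theta_1<\dots<\theta_n$, subtracting each factor from the next gives
\[ s(\theta_1)\wedge\dots\wedge s(\theta_n)=\int_{\theta_{i-1}<\xi_i<\theta_i}s(\theta_1)\wedge s'(\xi_2)\wedge\dots\wedge s'(\xi_n)\,d\xi. \]
When $\theta_1$ and $\xi$ are fixed, $\theta_2,\dots,\theta_n$ range over disjoint intervals. The product of their lengths is at most $(\Lambda/(n-1))^{n-1}$. Summing over the orders of the marked points, we get
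\[ \nu_d\{\Lambda\le \ell d\}\le C^n n\,\ell^{n-1}I,\qquad I=\int_{\mathcal M_d}|s(\theta_1)\wedge s'(\theta_2)\wedge\dots\wedge s'(\theta_n)|\,d\theta. \]
It remains to show that $I\le (Cd)^n$.

On the manifold of flags (a point on a line in $\RP^2$), let $\varpi$ be the product of two $1$-forms: the velocity of the point along the line, and the angular velocity of the line. It is a smooth $2$-form, defined up to sign. Lift the curve to this manifold by its tangent lines. The contraction of $\varpi$ with the velocity of the lift is $\pm s'(\theta)$. So $I$ is the integral of the modulus of a product of pull-backs: that of the area form at the first marked point, and those of $\varpi$ at the others.

At each point, these $2$-forms are bounded combinations of finitely many forms $da\wedge db$. Here $a,b$ are ratios of two coordinates of the point or of the line, and take values in $[-1,1]$. Expand the product and apply the area formula. We find that $I$ is at most $C^n$ times the largest number of nondegenerate solutions of a system which prescribes two such ratios at each marked point.

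Normalize $t_1,t_2,t_3$ to $\infty,0,1$. The unknowns are $U\in\CP^{3d+2}$ and $t_4,\dots,t_n$. The point is $U(t_i)$ and the line is $U(t_i)\times U'(t_i)$. So each equation has degree at most $2$ in $U$ and at most $2d$ in its own $t_i$. The multihomogeneous B\'ezout theorem allows at most $2^6(8d)^{n-3}$ nondegenerate solutions.
\end{proof}

We will use the next inequality twice.

\begin{lemma}\label{lem:pack}
Let $D(s_k,\rho_k)$ be disjoint discs with real centers $s_k$ and radii $\rho_k$. If $|t-s_j|\le\rho_j/2$, then $\sum_{k\ne j}\rho_j\rho_k|t-s_k|^{-2}\le 8$.
\end{lemma}
\begin{proof}
On the $k$-th disc $|t-x|\le2|t-s_k|$. So $\rho_k|t-s_k|^{-2}$ is at most twice the integral of $|t-x|^{-2}$ over the real diameter of that disc. The integral over all real $x$ with $|x-s_j|\ge\rho_j$ is at most $4/\rho_j$.
\end{proof}

\section{The complex case}
\subsection{Stable maps}
Let $\overline M=\overline M_{0,0}(\CP^2,d)$ be the space of stable maps. It is a normal projective variety with finite quotient singularities, and it contains $V_d$ as a Zariski open set. Let $H$ be the class of the divisor $D_p$ of curves through a point $p$, so that $H^n=N_d$. Let $T$ be the class of the divisor of curves tangent to a line. Both classes are nef \cite{CHS}.

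Kontsevich's recursion can be written as follows \cite[\S3.1]{Zinger}:
\begin{equation}\label{eq:rec}
\begin{split}
\bar N_d&=\sum_{j+k=d}\frac{jk\,[(3j-2)(3k-2)(d+2)+8(d-1)]}{6(3d-1)(3d-2)(3d-3)}\bar N_j\bar N_k\\
&\ge\frac1{162\,d^2}\sum_{j+k=d}j^2k^2\bar N_j\bar N_k.
\end{split}
\end{equation}
In particular $\bar N_d/648$ is supermultiplicative, and so
\begin{equation}\label{eq:fekete}
\bar N_d\le 648\,\varkappa^d.
\end{equation}

\begin{lemma}\label{lem:KT}
For $\eps\ge0$ we have $(H+\eps(H+T))^n\le e^{C\eps d}N_d$.
\end{lemma}
\begin{proof}
By \cite[Lemma 2.3.1]{Pand},
\[ T=\frac{d-1}{d}H+\sum_{1\le j\le d/2}\frac{j(d-j)}{d}K^j, \]
where $K^j$ is the divisor of maps with two components, of degrees $j$ and $d-j$. Counting such maps through $n-1$ points and using \eqref{eq:rec} gives
\[ H^{n-1}T=\frac{d-1}{d}N_d+\frac{(3d-2)!}{2d}\sum_{j+k=d}j^2k^2\bar N_j\bar N_k\le CN_d. \]
By the Khovanskii--Teissier inequalities \cite[\S1.6]{Laz}, the sequence $H^{n-k}(H+T)^k$ is log-concave. Hence it is at most $C^kN_d$, and the binomial theorem finishes the proof.
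\end{proof}

We normalize $dd^c$ so that $dd^c\log|g|=[g=0]$, and set
\[ S=\int[D_p]\,d\mu(p). \]
This closed positive current lies in the class $H$. Its local potentials are $\int\log|F(p)|\,d\mu(p)$, where $F$ is an equation of the curve and $p$ is represented by a unit vector. They are continuous because $\mu$ has bounded density. Products of currents with continuous potentials are taken in the sense of Bedford and Taylor \cite{BT82}.

\subsection{A general construction}
Our local model is the cubic
\[ u_*(\tau)=(\tau+\tau^3,\ \tau^2). \]
It is an immersion and is generically injective. It has a solitary node at $u_*(\pm i)=(0,-1)$, with tangent vectors $(-2,\pm2i)$.

An \emph{anchor} of a curve $u\in V_d$ is one of the $d$ simple zeros of $x(t)$. At an anchor $t_0$ there is a unique M\"obius parameter $\tau$ with $x=\tau+O(\tau^3)$. It is given by
\begin{equation}\label{eq:tau}
t=t_0+\frac{\tau}{x'(t_0)+\tau\,x''(t_0)/(2x'(t_0))}.
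\end{equation}
For the $j$-th anchor we call this parameter $\tau_j$, and we write the curve in it as
\[ u_j(\tau)=u_*(\tau)+\sum_{k\ge0}b_{jk}\tau^k. \]
The $b_{jk}\in\C^2$ are locally holomorphic functions on $V_d$. Define
\[ \beta_j=\sup_{k\ge0}\frac{\log|b_{jk}|}{k+1},\qquad \gamma_j=\sum_{k\ge0}2^{-k}\log\bigl(1+16^k|b_{jk}|^2\bigr), \]
\[ \Phi=\sum_{j=1}^d\bigl(\log(1+e^{\beta_j})+\gamma_j\bigr). \]
The function $\beta_j$ is finite, since $d>3$, and it is lower semicontinuous. It is also upper semicontinuous. Indeed, if $\beta_j<a$ at some curve, then the nearby maps $u_j$ are uniformly bounded on a disc of radius greater than $e^{-a}$, and Cauchy's estimates control all large $k$. Moreover $0\le\gamma_j\le8\beta_j^++C$, and the series converges locally uniformly. Thus $\beta_j$, $\gamma_j$ and $\Phi$ are continuous and plurisubharmonic, and $\Phi$ is single valued on $V_d$.

\begin{lemma}\label{lem:mass}
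Let $r>0$ and let $\chi$ be a bounded continuous function on $V_d$. If the current $S'=S+r^2dd^c\Phi+dd^c\chi$ is positive on $V_d$, then
\[ \int_{V_d}(S')^n\le e^{Cr^2d}N_d. \]
\end{lemma}
\begin{proof}
Let $\mathcal D$ be the sum of $D_o$ and the divisor of curves tangent to $X=0$. It has class $H+T$. Let $\Delta$ be a local equation of $\mathcal D$. We bound the $\beta_j$ near a general point of each prime divisor in $\overline M\setminus V_d$. The constants in these local bounds may depend on that point.

Suppose first that the divisor is not in $\mathcal D$; this includes the $K^j$. Each anchor tends to a simple zero of $x$ at a smooth point of the limiting domain. In a suitable M\"obius parameter the maps converge uniformly near that point. So $\beta_j$ is bounded above.

At a general tangency, the same holds for all anchors but two. For these, $|x'(t_0)|^2$ is comparable to $|\Delta|$ and $x''(t_0)$ is bounded. By \eqref{eq:tau}, $u_j$ is bounded on a disc of radius comparable to $|\Delta|$.

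At a general point of $D_o$ there is one exceptional anchor. There $|Z(t_0)|$ and $1/|x'(t_0)|$ are comparable to $|\Delta|$, and $x''(t_0)/x'(t_0)=O(1/|\Delta|)$. By \eqref{eq:tau}, we have $|Z|\ge|Z(t_0)|/2$ on a small fixed disc in $\tau$. So $u_j=O(1/|\Delta|)$ on that disc.

In the last two cases Cauchy's estimates give $\beta_j\le-\log|\Delta|+O(1)$. Hence in all cases $\Phi+18\log|\Delta|$ is bounded above.

On a normal space, a plurisubharmonic function extends across an analytic set near which it is bounded above, and across any analytic set of codimension at least two \cite{GR}. So $S'$ is the restriction of a closed positive current on $\overline M$ in the nef class $H+18r^2(H+T)$.

The mass of $(S')^n$ on $V_d$ is at most the top self-intersection of this class. To see this, pass to a resolution and add a small K\"ahler form, so that the class becomes K\"ahler. Then truncate the potential from below, without changing it near a given compact subset of $V_d$. Lemma \ref{lem:KT} now gives the result.
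\end{proof}

\subsection{Solitary nodes}
If $\beta_j<-L$ and $L$ is large, then $u_j$ is close to $u_*$ on a large disc. It therefore has a node
\[ v_j=(v_j^1,v_j^2)=u_j(z_j^+)=u_j(z_j^-),\qquad z_j^\pm\text{ close to }\pm i, \]
which depends holomorphically on the curve. Differentiating this identity, and computing $\alpha$ in the parameter $\tau_j$, we get
\begin{equation}\label{eq:node}
\alpha_{z_j^\pm}=\det\bigl(u_j'(z_j^\pm),dv_j\bigr).
\end{equation}

\begin{lemma}\label{lem:node}
If $L$ is a large enough absolute constant, the anchors with $\beta_j<-L$ have the following properties.
\begin{enumerate}
\item The discs $\{|\tau_j|\le10\}$ of distinct anchors are disjoint.
\item There are smooth positive $(1,1)$-forms $S_j$, defined where $\beta_j<-L$ and extended by zero, such that $S\ge\sum_jS_j$ and, where $\beta_j<-L$,
\[ dd^c|v_j|^2\le C\bigl(S_j+|\im v_j|^2\,dd^c\gamma_j\bigr). \]
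\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that the discs of two anchors $j,k$ meet, along a sequence with $L\to\infty$. Then $u_j=u_k\circ A$ for a M\"obius map $A$, and $A(a)=b$ for some $|a|,|b|\le10$. Differentiate twice at $a$. Since $u_*$ is an immersion, $|A'(a)|$ is bounded above and below, and $|A''(a)|$ is bounded. So along a subsequence $A$ tends to a M\"obius map $A_\infty$ with $u_*=u_*\circ A_\infty$. This forces $A_\infty$ to be the identity. Then $A^{-1}(0)$ is a zero of the first coordinate of $u_j$ which tends to $0$. By Hurwitz's theorem it eventually equals $0$, so $j=k$.

(2) The map $\tau\mapsto\im u_*(\tau)\in\R^2$ is a local diffeomorphism at $\pm i$. So $\im u_j$ has a unique zero $q^\pm$ near $\pm i$, and $|q^\pm-z_j^\pm|\le C|\im v_j|$. The point $p^\pm=u_j(q^\pm)\in\R^2$ depends smoothly on the curve, and
\[ \det\bigl(u_j'(q^\pm),dp^\pm\bigr)=\alpha_{q^\pm}. \]
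The real linear map $\det(u_j'(q^\pm),\cdot):\R^2\to\C$ is bounded and has bounded inverse. Hence $p^\pm$ is a submersion, and its fibre over $p$ is a local branch of $D_p$. Let $S_j$ be the average of these fibres with respect to $\mu$, summed over the two signs. It is the sum of the two suitably oriented forms $(p^\pm)^*\mu$. As a Hermitian form it therefore satisfies
\[ S_j\ge c\,(|\alpha_{q^+}|^2+|\alpha_{q^-}|^2). \]
By (1), different anchors use different branches of $D_p$. This gives $S\ge\sum_jS_j$.

The two tangents at the node are uniformly independent. By \eqref{eq:node} and Cauchy's estimates, every variation satisfies
\[ |\dot v_j|^2\le C\sum_\pm|\alpha_{z_j^\pm}|^2\le C\sum_\pm|\alpha_{q^\pm}|^2+C|\im v_j|^2\sup_{|\tau|\le2}|\dot u_j|^2. \]
The supremum is at most $2\sum_k8^k|\dot b_{jk}|^2$. Since $16^k|b_{jk}|^2\le1$, this Hermitian form is at most $C\,dd^c\gamma_j$.
\end{proof}

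Fix such an $L$. A \emph{pattern} of a real curve is a real anchor with $\beta_j<-L-1$. Its node $v_j$ is solitary, and we write $z_j=z_j^+$. For $\delta>0$, call a marked point $t_i$ \emph{$\delta$-active} if there is a pattern $j$ such that:
\begin{itemize}
\item $t_i$ is the only marked point with $|\tau_j|\le1$;
\item replacing $\alpha_{t_i}$ by $\alpha_{z_j}$ multiplies $|\alpha_{t_1}\wedge\dots\wedge\alpha_{t_n}|$ by at least $\delta$. Both covectors are computed in the parameter $\tau_j$.
\end{itemize}
Let $\mathcal A_\delta$ be the number of $\delta$-active points of a marked curve.

\begin{thm}\label{thm:compare}
There are $c,C>0$ such that, for all $\delta>0$ and $0<r\le1$,
\[ \int_{\mathcal M_d}(1+c\delta r)^{\mathcal A_\delta}\,d\nu_d\le e^{Cr^2d}N_d. \]
\end{thm}
\begin{proof}
\emph{Step 1: a new current.} Choose smooth functions $\theta$ on $\R$ and $b$ on $\R^2$, with values in $[0,1]$, as follows. The function $\theta$ equals $1$ below $-L-1$ and $0$ above $-L-\frac12$. The function $b$ equals $1$ near the origin and has compact support in the open unit disc. Put
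\[ \psi_j=|\im v_j^1|+|\im v_j^2|,\qquad \chi_j=r\,\theta(\beta_j)\,b(\im v_j/r)\,\psi_j. \]
The function $\chi_j$ is supported in $O_j=\{\beta_j<-L,\ |\im v_j|<r\}$. The sum $\sum_j\chi_j$ is single valued, continuous and bounded on $V_d$.

As a function of $v_j$, the product $rb\psi_j$ is $O(r^2)$ and its gradient is $O(r)$. Its $dd^c$ equals $rb\,dd^c\psi_j$ up to a bounded form. On the support of $\theta'$ we have
\[ dd^c\log(1+e^{\beta_j})\ge c\,(dd^c\beta_j+d\beta_j\wedge d^c\beta_j). \]
The Leibniz rule, with Cauchy--Schwarz for the mixed terms, now gives
\begin{equation}\label{eq:corner}
dd^c\chi_j+Cr^2dd^c\log(1+e^{\beta_j})\ge r\,\theta b\,dd^c\psi_j-C\mathbf 1_{O_j}\,dd^c|v_j|^2.
\end{equation}
(The computation is made for smooth plurisubharmonic functions in place of $\beta_j$. The inequality survives their locally uniform convergence to $\beta_j$.) Note that $dd^c\psi_j\ge0$. By \eqref{eq:corner} and Lemma \ref{lem:node}(2), there is a constant $\eps_0>0$ for which
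\[ S'=S+r^2dd^c\Phi+\eps_0\,dd^c\sum_j\chi_j \]
is positive on $V_d$. By Lemma \ref{lem:mass}, the total mass of $(S')^n$ is at most $e^{Cr^2d}N_d$.

\emph{Step 2: its real mass.} Fix a real curve and let $\mathcal P$ be its set of patterns. Near this curve, $\theta b=1$ for all $j\in\mathcal P$. So \eqref{eq:corner} shows that, for some local K\"ahler form $\omega$,
\begin{equation}\label{eq:dom}
S'+\omega\ge S+\eps_0r\sum_{j\in\mathcal P}dd^c\psi_j.
\end{equation}
Both sides are positive and have continuous potentials, so the inequality passes to $n$-th powers.

The form $\omega$ does not affect the mass on the real locus. Indeed, $(S'+\omega)^n-(S')^n=\omega\wedge R$, where $R$ is closed and positive of bidimension $(1,1)$. Take local coordinates in which the real locus is $\R^n$, and let $g_\eps=(|\im z|^2+\eps^2)^{1/2}$. This function is plurisubharmonic, and along $\R^n$ the form $dd^cg_\eps$ is at least a fixed multiple of $\omega/\eps$. The local mass of $dd^cg_\eps\wedge R$ stays bounded as $\eps\to0$, by the Chern--Levine--Nirenberg inequality. Hence $\omega\wedge R$ gives no mass to $\R^n$.

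All the currents on the right of \eqref{eq:dom} are averages of divisors, because $dd^c|\im v|=\frac1\pi\int_\R[v=a]\,da$. By Fubini's theorem, their products are the averages of the corresponding intersections. Retain only the real transverse intersection points and apply the area formula, as in Proposition \ref{prop:KR}. Let $\mathcal J\subseteq\mathcal P$ have $k$ elements and choose $a_j\in\{1,2\}$. On the real locus, $S^{n-k}\wedge\bigwedge_{j\in\mathcal J}dd^c|\im v_j^{a_j}|$ is then at least
\[ \pi^{-k}\int\Bigl|\bigwedge_{j\in\mathcal J}dv_j^{a_j}\wedge\alpha_{t_1}\wedge\dots\wedge\alpha_{t_{n-k}}\Bigr|\prod_i f(u(t_i))\,dt_i. \]
By \eqref{eq:node}, $\alpha_{z_j}$ is a bounded combination of $dv_j^1$ and $dv_j^2$. Expanding the $n$-th power of \eqref{eq:dom}, we obtain on the real locus
\begin{equation}\label{eq:realmass}
(S')^n\ge\sum_{\mathcal J\subseteq\mathcal P}(cr)^{|\mathcal J|}\varrho_{\mathcal J},
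\end{equation}
where
\[ \varrho_{\mathcal J}=\frac{n!}{(n-k)!}\int\Bigl|\bigwedge_{j\in\mathcal J}\alpha_{z_j}\wedge\alpha_{t_1}\wedge\dots\wedge\alpha_{t_{n-k}}\Bigr|\prod_i f(u(t_i))\,dt_i. \]
Being a pattern is an open condition. Cover each of the sets on which the number of patterns is constant by countably many neighbourhoods as above. This shows that \eqref{eq:realmass} holds globally, with $\mathcal P$ the set of patterns of the variable curve.

\emph{Step 3: simultaneous replacements.} Suppose that each pattern $j\in\mathcal J$ carries an active point $y_j$. Replace all the $\alpha_{y_j}$ by the $\alpha_{z_j}$. By \eqref{eq:vander}, the modulus of the wedge product is multiplied by the $k$ individual factors, each at least $\delta$, and by $\prod_{j<l}|Q_{jl}|$, where
\[ Q_{jl}=\frac{(z_j-z_l)(y_j-y_l)}{(z_j-y_l)(y_j-z_l)}=\exp\int_{y_j}^{z_j}\!\!\int_{y_l}^{z_l}\frac{dt\,dt'}{(t-t')^2}. \]
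This is a cross-ratio, so we may use a real parameter $t$ whose point at infinity lies outside all the discs $\{|\tau_j|\le10\}$. Then $t=s_j+\lambda_j\tau_j/(1-\lambda_j'\tau_j)$, with real coefficients and $|\lambda_j'|<1/10$. The disc $\{|\tau_j|\le10\}$ contains $D(s_j,5|\lambda_j|)$. The concentric disc of half this radius contains $y_j$ and $z_j$. Lemma \ref{lem:pack} gives $\sum_{l\ne j}\bigl|\log|Q_{jl}|\bigr|\le32$. So the total factor is at least $(c\delta)^k$.

There are $n!/(n-k)!$ ways to label the active points, and $\int_{-1}^1f(u_j(\tau))\,d\tau\le C$. Thus the marked curves over $u$ in which every pattern of $\mathcal J$ carries an active point have total $\nu_d$-density at most $(C/\delta)^k\varrho_{\mathcal J}$. Multiply by $(c\delta r)^k$ with $c$ small, sum over $\mathcal J$, and use \eqref{eq:realmass}. This gives $\int(1+c\delta r)^{\mathcal A_\delta}d\nu_d\le\int_{V_d}(S')^n$, and Step 1 completes the proof.
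\end{proof}

\section{The average number of active points on a random curve}
We will create active points by adding a bounded number of poles to $u$. In this section we normalize $t_1,t_2,t_3$ to $\infty,0,1$ and take $Z$ monic of degree $d$. Up to a null set, the coefficients of $X,Y,Z$ and $t_4,\dots,t_n$ are then coordinates on $\mathcal M_d$.

\subsection{Room for a perturbation}
A new pole moves all the marked points. The next lemma will keep their total displacement bounded.

\begin{lemma}\label{lem:local}
For every $\eps>0$ there is a constant $C$ with the following property. Let $D(s_k,\rho_k)$ be at most $n$ disjoint discs with real centers, and let $t_2,\dots,t_n$ be real points outside them. For all but $\eps n$ indices $j$, there is a real linear combination $g$ of the functions $e_k=\rho_k/(t-s_k)$ such that, with $\sigma=(t-s_j)/\rho_j$,
\[ |g-1/\sigma|\le C\quad\text{for }|\sigma|\le\tfrac12,\qquad\qquad\sum_{i=2}^n\Bigl|\frac{g(t_i)}{\sigma(t_i)}\Bigr|\le C. \]
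\end{lemma}
\begin{proof}
Fix an integer $B\ge20/\eps$. Given a set $R$ of indices, call $j\in R$ \emph{good for $R$} if some real combination $G$ of the $e_k$, $k\in R$, satisfies
\[ |G-e_j|\le C\ \text{ on }D(s_j,\rho_j/2),\qquad \sum_i|G(t_i)|^2\le C. \]
We claim that, for a suitable $C=C(B)$, at most $5n/B$ elements of $R$ are not good.

List the points $t_i$ and $s_k+\rho_k/2$ in increasing order as $x_1<x_2<\cdots$. There are at most $2n$ of them. Put $x_0=-\infty$. The function $e_k$ is monotone on each side of its pole and takes values in $[-1,2]$ at these points. So $\sum_a|e_k(x_a)-e_k(x_{a-1})|\le6$.

In $\R^R$ consider the subspace of coefficient vectors whose functions vanish at $x_B,x_{2B},\dots$. Let $\Pi$ be the orthogonal projection onto it. The codimension is at most $2n/B$, so $\Pi_{jj}\ge\frac12$ for all but $4n/B$ indices. Put $G_j=\sum_k\Pi_{kj}e_k$. Each $x_a$ is fewer than $B$ steps to the right of a zero of $G_j$, and composing with $\Pi$ does not increase Hilbert--Schmidt norms. Hence
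\[ \sum_j\sum_a|G_j(x_a)|^2\le B^2\sum_j\sum_a|G_j(x_a)-G_j(x_{a-1})|^2\le36B^2n. \]
So $\sum_a|G_j(x_a)|^2\le36B^3$ for all but $n/B$ indices.

For the indices that remain, let $G=G_j/\Pi_{jj}$. Its coefficients have modulus at most $2$, and that of $e_j$ is $1$. By Lemma \ref{lem:pack}, $|(G-e_j)'|\le16/\rho_j$ on $D(s_j,\rho_j/2)$. Since $G(s_j+\rho_j/2)$ is bounded, $j$ is good. This proves the claim.

Now let $R$ be a uniformly random set of indices. The law of $R\cup\{j\}$ is that of $R$ conditioned on $j\in R$. So on average at most $10n/B$ indices $j$ fail to be good for $R\cup\{j\}$. The same is true for the complement $R^c$. Hence for some $R$, all but $\eps n$ indices $j$ are good for both $R\cup\{j\}$ and $R^c\cup\{j\}$. Let $G$ and $\tilde G$ be the two corresponding functions. Their only common pole is $s_j$. So $g=\sigma G\tilde G$ has simple poles and vanishes at infinity. The first estimate is immediate, and the second follows from Cauchy--Schwarz.
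\end{proof}

Let $A\ge1$. A \emph{site} of a marked curve is a pair $(s,\rho)$, with $s$ a real zero of $Z$ and $\rho\in2^{\mathbb Z}$, such that the following hold in the parameter $\sigma=(t-s)/\rho$.
\begin{itemize}
\item[(S1)] The disc $|\sigma|<1$ contains no marked point. For $0<|\sigma|<1$ we have $|\sigma u|\le A$ and $|\sigma^2\partial_\sigma u|\ge1/A$.
\item[(S2)] There is a real rational function $g$, with $Zg$ a polynomial of degree less than $d$, such that $|\sigma g-1|\le\frac12$ for $|\sigma|<1$ and $\sum_{i\ge2}|g(t_i)/\sigma(t_i)|\le A$.
\end{itemize}
By (S1), a marked curve has finitely many sites. Condition (S2) does not involve $X$ and $Y$. We choose $g$ as a semialgebraic function of $Z$, the marked points, $s$ and $\rho$ only.

\begin{lemma}\label{lem:sites}
There are constants $A$ and $c$ such that, whenever $\bar E_d\ge(\varkappa/2)^d$, in suitable orthonormal coordinates
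\[ M:=\int_{\mathcal M_d}\#\{\text{sites}\}\,d\nu_d\ge c\,d\,E_d. \]
\end{lemma}
\begin{proof}
By Lemma \ref{lem:length} there is a constant $\ell>0$ such that $\Lambda\ge\ell d$ on at least half of the mass of $\nu_d$. Fix a marked curve and choose the orthonormal coordinates uniformly at random. By Crofton's formula, $Z$ has on average $\Lambda/\pi$ real zeros.

Put $\xi=Z/X$ and $\eta=Y/X$, and let $\delta_0>0$ be small. Call a point of $\CP^1$ \emph{special} if it is a marked point, a critical point of $\xi$, or a zero of $Y$ or of $Y-X$. With multiplicities there are at most $7d$ special points. On average at most $C\delta_0d$ of them satisfy $|\xi|<\delta_0$. For the zeros of $Y-X$, this follows by averaging over the rotations that fix the form $Y-X$. For the other special points, use the rotations that fix $Y$. In the same way, on average at most $C\delta_0d$ zeros of $Z$ satisfy $|\eta|>1/\delta_0$.

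A component of $\{|\xi|<\delta_0\}$ on which $\xi$ has degree $k\ge2$ contains at least $k/2$ critical points. So the components that contain special points account, on average, for at most $C\delta_0d$ zeros of $Z$. Call a real zero $s$ of $Z$ \emph{regular} if its component contains no special point and $|\eta(s)|\le1/\delta_0$. Take $\delta_0$ to be a small multiple of $\ell$. By Fubini's theorem, in some coordinates the $\nu_d$-integral of the number of regular zeros is at least $\ell dE_d/(4\pi)$.

The component of a regular zero $s$ does not contain $t_1=\infty$, and $\xi$ maps it isomorphically onto the disc of radius $\delta_0$. On it, $\eta$ is holomorphic and omits $0$ and $1$. By Schottky's theorem, $|\eta|\le C$ where $|\xi|<\delta_0/2$. By Koebe's theorem, this part contains the disc $D(s,\rho)$ with $\rho=\delta_0/(8|\xi'(s)|)$. These discs are disjoint and contain no marked point. Apply Lemma \ref{lem:local} to them with $\eps=\ell/100$, and discard the exceptional ones. The integral of the number of remaining discs is at least $c\,d\,E_d$.

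On each remaining disc, $|\xi|\le\delta_0/2$ and $\xi=\pm\delta_0\sigma/8+O(\delta_0\sigma^2)$. Also $u=(1/\xi,\eta/\xi)$, and $|\sigma g-1|\le C|\sigma|$ for $|\sigma|\le\frac12$. Replace $\rho$ by a power of $2$ comparable to a small constant times $\rho$, and rescale $g$ so that $\sigma g$ is unchanged. Then (S1) and (S2) hold with a constant $A$.
\end{proof}

\subsection{Adding poles}
Let $J$ be the Jacobian determinant of $(u(t_1),\dots,u(t_n))$ in our coordinates, so that $\nu_d$ has density $|J|\prod_if(u(t_i))$. Consider the curve
\[ \tilde u=u+\sum_{l=1}^k\frac{a_l}{t-\zeta_l},\qquad a_l\in\C^2,\quad \zeta_l\in\C, \]
with $3k$ further marked points $t_{n+1},\dots,t_{n+3k}$. Let $\tilde J$ be the analogous determinant, taken with respect to the old coordinates, the $a_l$, the $\zeta_l$ and the new marked points. Put
\[ w(t)=Z(t)^{-3}\prod_{i=2}^n(t-t_i),\qquad \mathcal C=\det\bigl((t_i-\zeta_l)^{-e}\bigr). \]
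The rows of this determinant are indexed by $i>n$, and its columns by the pairs $(l,e)$ with $e\in\{1,2,3\}$. It is a nonzero rational function, homogeneous of degree $-6k$.

\begin{lemma}\label{lem:jac}
The determinant $\tilde J$ is a polynomial in the $a_l$ and the coefficients of $X,Y$. Its part of lowest degree in the $a_l$ is
\[ \pm J\,\mathcal C\ \prod_{l=1}^k\det(u'(\zeta_l),a_l)^2\ \frac{\prod_{i>n}w(t_i)}{\prod_l w(\zeta_l)^3}. \]
\end{lemma}
\begin{proof}
The entries of the Jacobian matrix are affine in these variables, which gives the first assertion. For the second we may assume that all the data are generic.

The rows of $u(t_1)$ restrict us to variations with $\dot u(\infty)=0$. At every other marked point, use the covector $\det(u'(t_i),\cdot)$ and a covector $\vartheta_i$ with $\vartheta_i(u'(t_i))=1$. These form a unimodular basis. For $i\ge4$, expanding along the column of $t_i$ removes the row of $\vartheta_i$. Let $\mathcal N$ be the $(n-1)$-dimensional space of functions $P/Z^3$ with $\deg P\le3d-3$. Then $J$ is, up to sign, the product of the determinants of two maps. The first is
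\[ \dot u\mapsto\bigl(\det(u',\dot u),\ \vartheta_2(\dot u(t_2)),\ \vartheta_3(\dot u(t_3))\bigr)\in\mathcal N\oplus\C^2. \]
The second is the evaluation of $\mathcal N$ at $t_2,\dots,t_n$. The same description holds for $\tilde J$, with a space $\tilde{\mathcal N}\supset\mathcal N$. As coordinates on $\tilde{\mathcal N}/\mathcal N$ we take the coefficients of the polar terms $(t-\zeta_l)^{-e}$.

For the first map, write $a_l=\eps\hat a_l$ and $D_l=\det(u'(\zeta_l),\hat a_l)$. Replace the three coordinate variations of $(a_l,\zeta_l)$ by
\[ \frac{\hat a_l}{t-\zeta_l},\qquad\frac{\hat a_l}{(t-\zeta_l)^2},\qquad\frac{u'(\zeta_l)}{t-\zeta_l}. \]
This extracts a factor $\pm\eps/D_l$. Among all the variations, only the third of these gives $\det(\tilde u',\dot u)$ a triple pole at $\zeta_l$. Its coefficient is $\eps D_l$. Expand along these $k$ rows and set $\eps=0$ in what remains. The old variations now map into $\mathcal N\oplus\C^2$ as before. The first two new variations give a triangular block with diagonal $(D_l,D_l)$. So to lowest order the first determinant is multiplied by $\pm\prod_l(\eps D_l)^2$.

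For the second map, the functions $w(t)(t-\zeta_l)^{-e}$ span a complement of $\mathcal N$ in $\tilde{\mathcal N}$, and they vanish at $t_2,\dots,t_n$. Their polar terms have determinant $\prod_lw(\zeta_l)^3$. Their values at the new marked points have determinant $\mathcal C\prod_{i>n}w(t_i)$. The second determinant is multiplied by the latter number and divided by the former.
\end{proof}

The polynomial $\tilde J$ may have large degree, and we know only its lowest term. A Cauchy distributed perturbation needs nothing more. If $\eps$ has density $1/(\pi(1+\eps^2))$, the Poisson formula gives $\EE\log|\eps-z|=\log\max_\pm|z\pm i|$. Hence for every nonzero polynomial $P$ and every $a\ge0$,
\begin{equation}\label{eq:cauchy}
\begin{gathered}
\EE\log|P(\eps)|\ge\log|\text{lowest nonzero coefficient of }P|,\\
\EE\log(1+a^2\eps^2)=2\log(1+a).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:insert}
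There is an integer $m\ge1$ with the following property. Put $d'=d+2m$ and $n'=n+6m$. For every $q>0$ there are $\delta,c>0$ such that, whenever
\[ \bar E_d\ge(\varkappa/2)^d\qquad\text{and}\qquad\bar E_{d'}\le q\bar E_d, \]
we have, in suitable orthonormal coordinates,
\[ \frac1{n'!}\int_{\mathcal M_{d'}}\mathcal A_\delta\,d\nu_{d'}\ge c\,d\,\bar E_d. \]
\end{prop}
\begin{proof}
Take $A$, $M$ and the coordinates from Lemma \ref{lem:sites}.

\emph{Step 1: the choice of $m$.} Let $R=2e^{L+2}$. By \eqref{eq:tau} and Cauchy's estimates there is $\eps_1>0$ with the following property. If a real curve is within $\eps_1$ of $u_*$ on $|\tau|\le R$, for some real M\"obius parameter $\tau$, then it has a pattern $j$ with $|\tau_j-\tau|\le1/10$ on $|\tau|\le3$.

Approximate Cauchy's integral over $|\tau|=2R$ by Riemann sums. We find an integer $m$, and non-real points $\zeta_1^0,\dots,\zeta_m^0$ on this circle, with the following property. For every $p\in\R^2$ with $|p|\le2A$, there are bounded $a_l^0\in\C^2$ such that
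\begin{equation}\label{eq:runge}
\Bigl|\,p+\sum_{l=1}^m\Bigl(\frac{a_l^0}{\tau-\zeta_l^0}+\frac{\bar a_l^0}{\tau-\bar\zeta_l^0}\Bigr)-u_*(\tau)\Bigr|\le\frac{\eps_1}2\qquad(|\tau|\le R).
\end{equation}

\emph{Step 2: a random insertion.} Choose a marked curve together with a site, according to the measure $\nu_d/M$ on such pairs. Work in the parameter $\sigma$ of the site. Independently choose:
\begin{itemize}
\item new marked points $\sigma_{n+1},\dots,\sigma_{n'}$, uniform in $I=(\frac25,\frac35)$;
\item poles $\zeta_1,\dots,\zeta_m$, each the sum of a uniform point of $I$ and an independent uniform point of the disc $D(0,\frac14)$;
\item residues $a=\eps\hat a\in(\C^2)^m$, with $\hat a$ uniform on the unit sphere and $\eps$ Cauchy distributed.
\end{itemize}
Call the resulting probability measure $\PP$. Put $\zeta_{m+l}=\bar\zeta_l$, let $\hat a_{m+l}$ be the conjugate of $\hat a_l$, and define
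\[ \tilde u=u+\eps\phi,\qquad\phi(\sigma)=\sum_{l=1}^{2m}\frac{g(\sigma)}{g(\zeta_l)}\,\frac{\hat a_l}{\sigma-\zeta_l}. \]
Almost surely this is a marked curve of degree $d'$. Write the pull-back of $\nu_{d'}$ to the space of data $(u,t,s,\rho,\sigma_i,\zeta,a)$ as $M\Gamma\,d\PP$.

The new marked curve determines these data, up to permuting and conjugating the $\zeta_l$. Indeed, $s$ is the nearest real pole to the left of the last marked point. Then $\rho$ is determined by the condition $\sigma_{n'}\in I$, and the $\zeta_l$ are the other poles in $D(s,\rho)$. This gives $Z$, $g$, $a$ and finally $u$.

The last $6m$ marked points of the new curve are consecutive on $\RP^1$. Among the relabelings of a marked curve that fix the label $n'$, the proportion with this property is $(6m)!\,n'\,n!/n'!$. Recall that $M\ge c\,d\,n!\,\bar E_d$. The area formula and the symmetry of $\nu_{d'}$ therefore give
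\begin{equation}\label{eq:upper}
\EE\,\Gamma\le C\frac{\bar E_{d'}}{\bar E_d}\le Cq,\qquad
\EE\bigl[\Gamma\,\mathbf 1_{\{t_{n'}\text{ is $\delta$-active}\}}\bigr]\le\frac{C}{d\,\bar E_d\,n'!}\int\mathcal A_\delta\,d\nu_{d'}.
\end{equation}
It remains to bound the last expectation from below. From now on constants may depend on $q$.

\emph{Step 3: the size of $\Gamma$.} We can write $\tilde u=u^\circ+\sum_l a_l/(\sigma-\zeta_l)$, where $u^\circ$ has denominator $Z$. The numerators of $u^\circ$ differ from $X,Y$ by $\eps$ times polynomials that do not depend on $X,Y$. So the passage from our data to the variables of Lemma \ref{lem:jac} is triangular, with Jacobian $\rho^{12m}$. Let $\mathsf p$ be the joint density of the new marked points, poles and residues. Up to a factor depending only on $m$,
\[ \Gamma=\frac1{\mathsf p}\cdot\frac{\rho^{12m}|\tilde J|}{|J|}\cdot\prod_{i\le n}\frac{f(\tilde u(t_i))}{f(u(t_i))}\cdot\prod_{i>n}f(\tilde u(t_i)). \]
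We take the expectation $\EE_a$ of $\log\Gamma$ over $a$ alone, one factor at a time.

For the first factor, the densities of $\sigma_i$ and $\zeta_l$ are bounded, and that of $a$ is proportional to $|a|^{1-4m}/(1+|a|^2)$. So $\EE_a\log\mathsf p\le C$.

For the second, $\tilde J$ is a polynomial in $\eps$. Replacing $u$ by $u^\circ=u+O(\eps)$ does not change the lowest coefficient given by Lemma \ref{lem:jac}. We apply \eqref{eq:cauchy}. The power of $\rho$ converts $\mathcal C$ to the parameter $\sigma$. By (S1), $|\partial_\sigma u(\zeta_l)|\ge1/A$, so $\EE_a\log|\det(\partial_\sigma u(\zeta_l),\hat a_l)|\ge-C$.

For the last two, \eqref{eq:f}, \eqref{eq:cauchy} and the symmetry of $\eps$ give
\[ \EE_a\log f(\tilde u(t_i))\ge\log f(u(t_i))-C\,\EE_a\log(1+|\phi(t_i)|). \]
At the old points, $\phi(t_1)=0$ and $|\phi(t_i)|\le C|g(t_i)/\sigma(t_i)|$. By (S2) their total loss is bounded. At the new points, $f(u(t_i))\ge c$ and $|\phi|\le C\sum_l|\sigma_i-\zeta_l|^{-1}$.

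Put $h=\log|w|$, regarded as a function of $\sigma$. Altogether,
\begin{equation}\label{eq:log}
\EE_a\log\Gamma\ge\Xi-\Upsilon,\qquad\Xi=\sum_{i>n}h(\sigma_i)-6\sum_{l=1}^mh(\zeta_l).
\end{equation}
Here $\Upsilon\ge0$ depends only on the $\sigma_i$ and $\zeta_l$. It has only logarithmic singularities, so $\EE\Upsilon\le C$.

The function $h$ is harmonic on $0<|\sigma|<1$. By the mean value property, given the marked curve and the site, $h(\zeta_l)$ and $h(\sigma_i)$ have the same mean $\bar h$. Hence $\EE\,\Xi=0$. By \eqref{eq:upper}, $\EE\log^+\Gamma\le C$. Together with \eqref{eq:log}, this gives both $\EE\log\Gamma\ge-C$ and $\EE\,\Xi^+\le C$. Therefore
\begin{equation}\label{eq:L1}
\EE|\log\Gamma|\le C,\qquad\EE|\Xi|\le C.
\end{equation}
Conditioning $\Xi$ on the marked curve, the site and $\zeta_1$, we get $\EE|h(\zeta_1)-\bar h|\le C$. The density of $\zeta_1$ is a positive constant on $D(\frac12,\frac3{20})$. By the mean value property and Markov's inequality, there is a constant $C_1$ such that, with probability at least $\frac12$, the marked curve and the site satisfy
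\begin{equation}\label{eq:osc}
|h-\bar h|\le C_1\quad\text{on }D(\tfrac12,\tfrac1{10}).
\end{equation}

\emph{Step 4: creating an active point.} Fix a marked curve and a site satisfying \eqref{eq:osc}. Put $\sigma=\frac12+\lambda\tau$, where $\lambda>0$ is a small constant. Take $a^0$ from \eqref{eq:runge}, with $p$ the value of $u$ at $\sigma=\frac12$. On $|\tau|\le3R$, both $u$ and $\log g$ vary by $O(\lambda)$, by (S1) and (S2).

Consider the event that $(\zeta_l-\frac12)/\lambda$ and $a_l/\lambda$ are within a small constant of $\zeta_l^0$ and $a_l^0$, that the last marked point has $|\tau|\le\frac12$, and that the other new marked points have $\sigma_i>\frac{11}{20}$. Its probability is bounded below by a positive constant. On this event $\tilde u$ is within $\eps_1$ of $u_*$ on $|\tau|\le R$. So it has a pattern $j$, and $t_{n'}$ is the only marked point with $|\tau_j|\le1$.

By \eqref{eq:vander}, the wedge product of the new curve, as a function of its last point, is proportional to
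\[ w\cdot\prod_{n<i<n'}(\sigma-\sigma_i)\prod_{l=1}^{2m}(\sigma-\zeta_l)^{-3}. \]
On $|\tau|\le2$ the modulus of each of these factors varies by a bounded ratio; for $w$ this is \eqref{eq:osc}. The same is true of $d\sigma/d\tau_j$. This disc contains $t_{n'}$ and $z_j$. Hence $t_{n'}$ is $\delta$-active, for a constant $\delta>0$.

So $t_{n'}$ is $\delta$-active with probability at least a constant $p_0>0$. By \eqref{eq:L1}, $\Gamma\ge e^{-2C/p_0}$ outside an event of probability $p_0/2$. The second expectation in \eqref{eq:upper} is therefore at least $\frac12p_0e^{-2C/p_0}$.
\end{proof}

\section{Asymptotics}
\subsection{The upper bound}
Proposition \ref{prop:insert} applies only when $\bar E_d$ does not jump between the degrees $d$ and $d+2m$. Since $E_d\le N_d$, a long run of jumps is itself a reason for $E_d$ to be small.

\begin{prop}\label{prop:upper}
There are $c,C>0$ such that $\bar E_d\le Ce^{-cd}\varkappa^d$.
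\end{prop}
\begin{proof}
Put $x_d=\bar E_d/\varkappa^d$. By \eqref{eq:fekete}, $x_d\le648$. Let $m$ be as in Proposition \ref{prop:insert}. We claim that for all large $d$,
\begin{equation}\label{eq:iter}
x_d\le\max\{Ce^{-cd},\ \tfrac12x_{d+2m}\}.
\end{equation}
We may assume that $x_d\ge2^{-d}$ and $x_{d'}\le2x_d$, where $d'=d+2m$. Then Proposition \ref{prop:insert} applies with $q=2\varkappa^{2m}$. It has two consequences. Since $\mathcal A_\delta\le n'$, we have $x_d\le Cx_{d'}$. Since $\bar E_{d'}\le q\bar E_d$, the mean of $\mathcal A_\delta$ under $\nu_{d'}/E_{d'}$ is at least $c\,d'$.

Theorem \ref{thm:compare} in degree $d'$ and Jensen's inequality now give constants $c_2,C_2>0$ such that
\[ E_{d'}\,e^{c_2rd'}\le e^{C_2r^2d'}N_{d'}\qquad(0<r\le1). \]
Take $r=\min\{1,c_2/(2C_2)\}$. With \eqref{eq:fekete} this yields $x_{d'}\le Ce^{-cd}$, and \eqref{eq:iter} follows.

Iterating \eqref{eq:iter} $k$ times gives $x_d\le\max\{Ce^{-cd},\,648\cdot2^{-k}\}$. Now let $k\to\infty$.
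\end{proof}

\subsection{The exponential law}
\begin{thm}\label{thm:main}
Let $\mu$ be a probability measure on $\RP^2$ with a positive $C^2$ density. Let $E_d$ be the average number of real rational curves of degree $d$ through $3d-1$ independent points with law $\mu$. There are $c,C>0$ such that, for all large $d$,
\[ e^{-Cd}\le\frac{E_d}{N_d}\le e^{-cd}. \]
\end{thm}
\begin{proof}
The upper bound follows from Proposition \ref{prop:upper} and \eqref{eq:DI}. The lower bound follows from Welschinger's inequality $E_d\ge W_d$ and \eqref{eq:IKS}.
\end{proof}

\begin{cor}\label{cor:main}
There are $c,C>0$ such that, for all large $d$, the proportion of real curves among the $N_d$ rational curves through the random points lies between $e^{-Cd}$ and $e^{-cd}$ with probability at least $1-e^{-cd}$.
\end{cor}
\begin{proof}
The lower bound holds for every generic configuration, by \eqref{eq:IKS}. For the upper bound, apply Markov's inequality to Theorem \ref{thm:main} and halve $c$.
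\end{proof}

\begin{thebibliography}{99}
\bibitem{BLLP} S. Basu, A. Lerario, E. Lundberg and C. Peterson, \emph{Random fields and the enumerative geometry of lines on real and complex hypersurfaces}, Math. Ann. 374 (2019); arXiv:1610.01205.
\bibitem{BT82} E. Bedford and B. A. Taylor, \emph{A new capacity for plurisubharmonic functions}, Acta Math. 149 (1982).
\bibitem{BT86} E. Bedford and B. A. Taylor, \emph{The complex equilibrium measure of a symmetric convex set in $\R^n$}, Trans. Amer. Math. Soc. 294 (1986).
\bibitem{BP} E. Brugall\'e and N. Puignau, \emph{Enumeration of real conics and maximal configurations}, J. Eur. Math. Soc. 15 (2013); arXiv:1102.1834.
\bibitem{CHS} I. Coskun, J. Harris and J. Starr, \emph{The ample cone of the Kontsevich moduli space}, Canad. J. Math. 61 (2009).
\bibitem{DK} A. Degtyarev and V. Kharlamov, \emph{Topological properties of real algebraic varieties: du c\^ot\'e de chez Rokhlin}, Russian Math. Surveys 55 (2000); arXiv:math/0004134.
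\bibitem{DI} P. Di Francesco and C. Itzykson, \emph{Quantum intersection rings}, in: The Moduli Space of Curves, Progr. Math. 129, Birkh\"auser, 1995.
\bibitem{GR} H. Grauert and R. Remmert, \emph{Plurisubharmonische Funktionen in komplexen R\"aumen}, Math. Z. 65 (1956).
\bibitem{IKS} I. Itenberg, V. Kharlamov and E. Shustin, \emph{Logarithmic equivalence of Welschinger and Gromov--Witten invariants}, Russian Math. Surveys 59 (2004); arXiv:math/0407188.
\bibitem{IM} I. Itenberg and G. Mikhalkin, \emph{On Block--G\"ottsche multiplicities for planar tropical curves}, Int. Math. Res. Not. (2013).
\bibitem{Kesten} H. Kesten, \emph{On the number of self-avoiding walks}, J. Math. Phys. 4 (1963).
\bibitem{KM} M. Kontsevich and Yu. Manin, \emph{Gromov--Witten classes, quantum cohomology, and enumerative geometry}, Comm. Math. Phys. 164 (1994).
\bibitem{Koosis} P. Koosis, \emph{The Logarithmic Integral I}, Cambridge University Press, 1988.
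\bibitem{Laz} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.
\bibitem{Pand} R. Pandharipande, \emph{Intersections of $\mathbb Q$-divisors on Kontsevich's moduli space $\overline M_{0,n}(\mathbb P^r,d)$ and enumerative geometry}, Trans. Amer. Math. Soc. 351 (1999); arXiv:alg-geom/9504004.
\bibitem{Sottile} F. Sottile, \emph{Enumerative real algebraic geometry}, arXiv:math/0107179.
\bibitem{Wel} J.-Y. Welschinger, \emph{Invariants of real symplectic 4-manifolds and lower bounds in real enumerative geometry}, Invent. Math. 162 (2005).
\bibitem{Zinger} A. Zinger, \emph{Some conjectures on the asymptotic behavior of Gromov--Witten invariants}, arXiv:1610.02971.
\end{thebibliography}
\end{document}
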